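\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\pair}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{Reconstruction of planar Gibbs sceneries\\ with iterated cross-correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the inverse problem of determining a random coloring of $\ZZ^2$ from the sequence of colors seen by a simple random walk whose positions are not observed. Den Hollander and Steif asked to what extent this is possible when the coloring is a Gibbs field. We prove almost sure reconstruction, up to a lattice isometry, for every translation invariant, finite range Gibbs measure that decorrelates across annuli of some fixed aspect ratio. Correlations need not be summable, and two colors suffice. The result covers the Ising model at every temperature, the critical one included, the critical Potts models with three and four colors, and the exponentially mixing fields. The proof has a parallel in imaging in random media. Windowed cross-correlations of the observations give a statistically stable but blurred image, and the blur is then removed using the separation of sparse sources. Long range dependence is handled by showing that it affects only a space of observables of small dimension.
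\end{abstract}

\section{Introduction}

A random walker that reports the color of each site it visits reveals something about the coloring, called the scenery, even if its path is hidden. Scenery reconstruction asks whether one infinite record of colors determines the scenery up to a symmetry of the lattice. Some sceneries cannot be reconstructed \cite{Lin}, so one draws the scenery at random and seeks an almost sure answer.

The theory deals mostly with independent colors. Benjamini and Kesten \cite{BK} showed that in one and two dimensions a fixed scenery can be distinguished from almost every other one. Matzinger \cite{Mat} reconstructed two-color sceneries on $\ZZ$. In the plane, L\"owe and Matzinger \cite{LM02} obtained reconstruction for independent uniform colors, provided that their number is very large. Theirs is the published result closest to ours. Fewer colors are needed in \cite{MPP}, where the observations come from a branching random walk.

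For dependent colors there is a result on $\ZZ$ in \cite{LM03}. The survey \cite[Section 4, Question 8]{dHS} asks how far reconstruction extends to dependent sceneries, and names the Gibbs fields. We know of no earlier result on this question in the plane. The critical Ising model shows what is at stake. Its spin correlations decay like $|x|^{-1/4}$, so the sum of $n$ observations has variance of order $n^{15/8}$. These fluctuations mask the local detail that we want to recover. Moreover, no finite correlation length separates the scenery into nearly independent pieces.

In this paper we answer the question for finite range Gibbs fields on $\ZZ^2$, under a scale invariant mixing condition that allows such critical behavior. Our use of cross-correlations echoes that of Borcea and Kocyigit \cite{BoK}, who locate wave sources through an unknown random medium. They use coherent interferometry \cite{BPT}, which replaces the distorted data by cross-correlations over limited windows. The result is statistically stable, and it is approximately the convolution of the source intensities with a known kernel. They then undo the blur, using that well separated clusters of sources interact weakly. For us the hidden path is the distortion and the scenery is the source. The convolution formula is \eqref{eq:blur} below. Our proof also has two stages, but the estimates differ, and we deblur with an exact argument about supports instead of $l_1$ optimization.

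Three ingredients make the proof work. The first is that cross-correlation can be iterated, and in two dimensions each iteration increases the number of useful statistics by more than it increases their noise. The second is that all but a few linear combinations of these statistics are free of long range correlations. The third is a deblurring theorem that uses only the finite energy property, with no assumption on mixing or percolation.

Several other ideas have influenced the proof. Cascades of nonlinear time averages appear in \cite{Mal}, and quadratic statistics that gain a logarithm in two dimensions appear in \cite{Lac}. The second ingredient is suggested by the relevant operators of renormalization theory \cite{Weg}. Detecting returns by comparison with an initial piece of the record is a standard step in reconstruction \cite{LM02,LeM}. Propagating linear information from a site to its last unknown neighbor is the infection rule of \cite{BG}.

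Section \ref{sect:form} states the problem and the result, and section \ref{sect:setup} collects the estimates on the scenery. The cross-correlations are built in section \ref{sect:corr} and used to locate the walker in section \ref{sect:loc}. The blur is removed in section \ref{sect:res}. Section \ref{sect:sum} is a summary. The longer calculations and the examples are in the appendices.

\section{Formulation of the inverse problem}
\label{sect:form}

We write $|\cdot|$ for the $l_1$ norm of a site and for the Euclidean norm of other vectors. The closed lattice ball is $B_r(x)$, and $B_r=B_r(0)$.

\subsection{The scenery and the data}

The scenery $\xi$ takes values in a finite set of at least two colors. Two of them are called black and white. Its law $\mu$ is a translation invariant Gibbs measure for a translation invariant, finite valued interaction of finite range $r_0$. We use two consequences.

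The \emph{Markov property} says that the law of $\xi$ in a finite set, given the rest, depends only on the sites within distance $r_0$ of the set. Parts of the set that are more than $r_0$ apart are conditionally independent. The \emph{finite energy property} says that for some $\delta>0$, each color has probability at least $\delta$ at each site, given all the other sites.

Let $\cF_R$ be generated by the colors outside $B_R$. We measure the dependence across an annulus by
\[
 I(r,R)=\EE\sum_{\sigma}
 \frac{\big[\mu(\xi|_{B_r}=\sigma\mid\cF_R)-\mu(\xi|_{B_r}=\sigma)\big]^2}{\mu(\xi|_{B_r}=\sigma)} ,
\]
and assume that there is an integer $M$ with
\begin{equation}
 I(r,Mr)\le 1/2\qquad\text{for all } r\ge1.
 \label{eq:H}
\end{equation}
Since $I$ decreases with $R$, we may take $M\ge\max\{2,r_0\}$.

Let $S$ be a simple random walk on $\ZZ^2$, independent of $\xi$, with $S_0=0$. The data are the record $\chi_t=\xi(S_t)$, for $t\ge0$. We write $\xi\cong\eta$ if $\xi=\eta\circ\gamma$ for an isometry $\gamma$ of $\ZZ^2$.

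\subsection{The reconstruction theorem}

\begin{theorem}
\label{thm:main}
If $\mu$ satisfies \eqref{eq:H}, there is a measurable map $\mathcal A$ from records to sceneries such that $\mathcal A(\chi)\cong\xi$ almost surely.
\end{theorem}

\noindent The aspect ratio $M$ is arbitrary, so \eqref{eq:H} allows correlations that decay like a small power of the distance. We verify it for the following fields in appendix \ref{ap:ex}.

\begin{corollary}
\label{cor:main}
Almost sure reconstruction is possible for:
\begin{enumerate}
\item every $\mu$ as above that mixes exponentially, in the sense that the law of $\xi|_{B_{R/2}}$ given $\cF_R$ is at expected total variation distance at most $Ce^{-cR}$ from its unconditional law;
\item the critical ferromagnetic Potts models with $q=2,3,4$ colors;
\item every Gibbs measure of the nearest neighbor ferromagnetic Ising model in zero field, at every inverse temperature $0\le\beta<\infty$.
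\end{enumerate}
\end{corollary}

\section{Setup of the analysis}
\label{sect:setup}

We extend $S$ to negative times by an independent walk. The scenery seen from the walker, together with the steps, is then stationary. We write $\EE^\xi_x$ for the expectation over a walk started at $x$ in a fixed scenery, $\EE^\xi=\EE^\xi_0$, and $p_t(x)=\PP(S_t=x)$. Positive constants $C,c$ may change from line to line. The standard random walk estimates that we use are in \cite{LL}.

\subsection{Screening of long range correlations}

A function $g$ of the scenery has \emph{radius} $r$ if it depends only on $\xi|_{B_r}$. We denote by $g(x)$ its value on the scenery seen from $x$.

\begin{lemma}
\label{lem:screen}
There is $\nu>0$ such that every $g$ of radius $r\ge1$ satisfies
\begin{equation}
 \|\EE[g|\cF_R]-\EE g\|_2\le C(r/R)^\nu\|g\|_2,\qquad R\ge r.
 \label{eq:mix}
\end{equation}
For all $p\ge1$ and $N\ge2$, the space of functions of radius $r$ has a subspace of codimension at most $C_p\log N$ on which $\EE g=0$ and
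\begin{equation}
 \|\EE[g|\cF_R]\|_2\le C_p(r/R)^p\|g\|_2,\qquad r\le R\le re^N.
 \label{eq:fast}
\end{equation}
The constant $C_p$ does not depend on $r$ or $N$.
\end{lemma}

\noindent The proof is in appendix \ref{ap:mom}. The lemma says that a few linear constraints turn the slow decay \eqref{eq:mix} into a decay as fast as we like. It follows from \eqref{eq:fast} that
\begin{equation}
 |\EE\, g(0)g(x)|\le C_p\big(1+|x|/r\big)^{-p}\|g\|_2^2,\qquad |x|\le re^N.
 \label{eq:fastcov}
\end{equation}

We call $f$ \emph{screened at radius} $r$ if it has radius $r$ and $\EE[f|\cF_r]=0$. For such $f$ and any local $g$, the sum
\[
 \pair{g}{f}=\sum_x\EE\, g(x)f(0)
\]
has finitely many nonzero terms. On screened functions this form is nonnegative, being a limit of variances per site. We write $g\equiv g'$ if $g-g'$ is a finite sum of terms $h(x)-h(0)$ with $h$ local. In that case $\pair{g}{f}=\pair{g'}{f}$.

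\subsection{Statistics of the record}

A \emph{statistic of length} $\ell$ is a function $Z$ of $\chi_0,\dots,\chi_\ell$. Its shift by $t$ is $Z_t$, and we put
\[
 g^+=\EE^\xi Z_0,\qquad g^-=\EE^\xi Z_{-\ell}.
\]
All the functions $\EE^\xi Z_t$ are equivalent under $\equiv$. Indeed, a change of $t$ only translates the contribution of each sequence of steps.

The noise of a stationary sequence $\Phi_t$ is $V_n(\Phi)=n^{-1}\EE\big(\sum_{0\le t<n}\Phi_t\big)^2$. For $t\ge0$, the difference $Z_t-g^+(S_t)$ has mean zero given $\xi$ and the walk up to time $t$. These differences are therefore uncorrelated at lags $\ell$ or more, even given $\xi$. This and $p_t\le C/(1+t)$ give, for any local $g$,
\begin{equation}
 V_n\big(Z-g^+(S)\big)\le2\ell\,\EE Z^2,\qquad
 V_n\big(g(S)\big)\le C\log(2n)\sum_{|x|\le n}|\EE\,g(0)g(x)|.
 \label{eq:noise}
\end{equation}

\subsection{Scales and moment formulas}

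Let $L$ be a large parameter, and let $o(1)$ refer to $L\to\infty$. The time windows have even lengths $T$ with
\[
 T_0\le T\le e^LT_0,\qquad e^{\Lambda L/10}\le T_0\le2e^{\Lambda L/10}.
\]
We denote by $\eps$ any quantity bounded for large $L$ by $e^{CL}T_0^{-c}$, where $C,c$ depend only on $\mu$. We fix $\Lambda\ge100$ so large that the finitely many such bounds used below are all at most $e^{-10L}$.

\begin{lemma}
\label{lem:avg}
Let $\Phi$ depend on the scenery in $B_{e^{3L}}$ and the first $e^{3L}$ steps, with $|\Phi|\le e^{7L}$. The average of its shifts $\Phi_t$ over any set of at least $e^{-3L}T_0$ times is within $\eps$ of $\EE\Phi$ in mean square norm.
\end{lemma}

Call a probability distribution $\kappa(x,y)$ \emph{smooth} if $\kappa\le e^LT_0^{-2}$, each value of $x-y$ has probability at most $e^LT_0^{-1}$, and a unit shift of either variable changes $\kappa$ by at most $T_0^{-1/4}$ in $l_1$ norm.

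\begin{lemma}
\label{lem:wick}
Let $f_1,\dots,f_4$ be screened at radius $e^L$ and bounded by $2e^L$, and put $Q_{ij}=\pair{f_i}{f_j}$. For smooth $\kappa,\kappa'$,
\begin{align*}
 &\Cov\Big(\sum_{x,y}\kappa(x,y)f_1(x)f_2(y),\sum_{x,y}\kappa'(x,y)f_3(x)f_4(y)\Big)\\
 &\qquad=\sum_{x,y}\kappa(x,y)\big[Q_{13}Q_{24}\kappa'(x,y)+Q_{14}Q_{23}\kappa'(y,x)\big]+\eps T_0^{-2}.
\end{align*}
\end{lemma}

\noindent Both lemmas are proved in appendix \ref{ap:mom}. The second says that screened functions have the fourth moments of a white noise.

Let $G_T=T^{-1}\sum_{T\le t<2T}p_t$. The bounds $p_t\le C/t$ and $\|p_{t+1}(\cdot+e)-p_t\|_1\le Ct^{-1/2}$, for unit vectors $e$, show that $G_T\le C/T$ and $\|G_T(\cdot+e)-G_T\|_1\le CT^{-1/2}$. Thus $G_T\otimes G_T$ and its translates are smooth. By the same bounds, the law of $(S_s,S_t)$ with independent uniform $s,t\in[T,2T)$ is smooth, and is bounded by $CT^{-2}\log T$. A convolution of two or four kernels $G_T$ has value at $0$ comparable to the reciprocal of the largest window.

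\section{Cross-correlations and the blurring kernel}
\label{sect:corr}

We need many statistics that respond to different features of the scenery and have little noise. They play the role of the receivers in array imaging.

\begin{definition}
\label{def:array}
An array of size $K$ at scale $L$ is a vector $Z=(Z^1,\dots,Z^K)$ of statistics of length $\ell\le e^L$, with $|Z|\le e^L$, that satisfies the following.
\begin{enumerate}
\item[(a)] There are vectors $f^\pm$, screened at radius $e^L$ and bounded by $2e^L$, with $\|g^\pm-f^\pm\|_2\le e^{-\Lambda L}$. For all choices of the two signs, $\pair{f^{a,\pm}}{f^{b,\pm}}=\delta_{ab}+O(e^{-L})$.
\item[(b)] For all unit vectors $v$ and all $n\le e^{\Lambda L}$, both $\ell\,\EE(v\cdot Z)^2$ and $V_n(v\cdot Z)$ are at most $L^{1+o(1)}$.
\end{enumerate}
\end{definition}

\begin{proposition}
\label{prop:array}
For each $\alpha\in\{0,\frac12,1,\frac32,\dots\}$ and all large $L$, there is an array of size $\lceil L^\alpha(\log L)^{1.1}\rceil$ at scale $L$.
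\end{proposition}

\noindent The proof is by induction on $\alpha$. Correlating $K$ statistics over about $L$ windows gives about $K^2L$ new ones, with noise about $L^2$. Thus $K=L^\alpha$ becomes $(L^2)^{\alpha+1/2}$.

\subsection{Normalization}
\label{sect:norm}

Both parts of the induction end with the following step. Suppose that we have statistics $Z$ of a common length $e^{o(L)}$, and functions $g\equiv g^+$ of radius $e^{o(L)}$. They depend linearly on a coefficient vector in a Euclidean space, whose dimension is much larger than $\log L$ and at most a power of $L$. Put $f=g-\EE[g|\cF_{e^L-r_0}]$, which is screened at radius $e^L$. Assume that for unit coefficients, $Z$ and $g$ are bounded by $e^{o(L)}$, the bounds in (b) hold, and
\begin{equation}
 \|g-f\|_2\le e^{-2\Lambda L},\qquad \pair{f}{f}\ge L^{-o(1)}.
 \label{eq:norm}
\end{equation}

Apply Lemma \ref{lem:screen} to $g^+$ and $g^-$, with $p=3\Lambda$ and $N=L^2$, and define $f^\pm$ like $f$. On a subspace of codimension $O(\log L)$ we get $\|g^\pm-f^\pm\|_2\le e^{-2\Lambda L}$. Since $g^\pm\equiv g$, all the pairings among $f,f^+,f^-$ then agree up to $O(e^{-2L})$. Choose a basis that is orthonormal for $\pair{f}{f}$. Its coefficient vectors, and their unit combinations, have norm at most $L^{o(1)}$, so it is an array. We may reduce its size by deleting entries.

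\subsection{The first array}

Let $\ell=\lceil(\log L)^{2/3}\rceil$. For $0<u<v<\ell/2$, let $Z^{uv}$ indicate that $\chi_0,\chi_u,\chi_v,\chi_\ell$ are all black. The number of these statistics is of order $(\log L)^{4/3}$. Take $g=g^+$, and restrict the coefficients by Lemma \ref{lem:screen} with $r=\ell$, $p=3\Lambda$ and $N=L^2$. Then \eqref{eq:fastcov} and \eqref{eq:noise} give (b), and \eqref{eq:fast} gives the first bound in \eqref{eq:norm}.

For the second bound, let $J=\{0,ue_1,ve_1,\ell e_1\}$ and
\[
 h^{uv}=\frac{\prod_{x\in J}\big(1_{\xi(x)\text{ black}}-1_{\xi(x)\text{ white}}\big)}{\mu\big(\xi|_J\,\big|\,\xi|_{J^c}\big)}.
\]
This function is bounded by $\delta^{-4}$ and screened at radius $\ell+r_0$. Let $F$ indicate that a given set of at most four sites is black. Conditioning outside $J$ shows that $\EE[Fh^{uv}]$ is one if that set is $J$, and zero otherwise.

A path of $\ell$ steps that visits $0$ and $\ell e_1$ is straight, and the restriction $u,v<\ell/2$ fixes its direction. Hence $\pair{g^{u'v'}}{h^{uv}}=4^{-\ell}\delta_{uu'}\delta_{vv'}$. Combine the $h^{uv}$ with the same unit coefficients as $Z$, and call the result $h$. The Cauchy--Schwarz inequality gives
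\[
 \pair{f}{f}\ge\frac{\pair{f}{h}^2}{\pair{h}{h}}\ge c\,16^{-\ell}\ell^{-4}=L^{-o(1)}.
\]
Section \ref{sect:norm} now proves the case $\alpha=0$.

\subsection{The induction step}

Take an array of size $K=\lceil L^\alpha(\log L)^{1.1}\rceil$ at scale $L$. We build one at scale $L'=L^2$. Average over a past and a future window,
\[
 X^a=\frac1T\sum_{T\le t<2T}Z^a_{-\ell-t},\qquad Y^b=\frac1T\sum_{T\le t<2T}Z^b_t.
\]
The past and the future are independent given $\xi$, so
\begin{equation}
 \EE^\xi[X^aY^b]=\sum_{x,y}G_T(x)G_T(y)g^{a,-}(x)g^{b,+}(y)
 \equiv\sum_z(G_T*G_T)(z)\,g^{a,-}(0)g^{b,+}(z).
 \label{eq:blur}
\end{equation}
Thus the cross-correlation sees the products of local features through the known kernel $G_T*G_T$.

Choose windows $T_j=D^jT_0\le e^LT_0$, where the absolute integer constant $D$ is fixed below. For $a\le b$, put
\[
 W^{abj}=\sqrt{T_j}\,\big(X^aY^b-\EE X^aY^b\big),\qquad g^{abj}=\EE^\xi W^{abj},
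\]
with $T=T_j$. There are $K'\ge cK^2L$ indices. The new statistics are the averages of the $W^{abj}$ over $n_0=6\max_jT_j$ consecutive shifts. After a common shift they have length $2n_0=e^{o(L')}$. For a unit coefficient vector, let $g$ be the corresponding combination of the $g^{abj}$. We check the assumptions of section \ref{sect:norm} at scale $L'$.

\medskip\noindent\textbf{The signal.}
Replacing $g^\pm$ by $f^\pm$ in \eqref{eq:blur} makes a negligible error, by (a). Lemma \ref{lem:wick} gives, uniformly in $x$,
\begin{equation}
 \EE\,g^{abj}(0)g^{a'b'j'}(x)=
 \big[\delta_{aa'}\delta_{bb'}+\delta_{ab'}\delta_{ba'}+O(e^{-L})\big]
 \sqrt{T_jT_{j'}}\,(G_{T_j}*G_{T_{j'}})(x)^2+\eps T_0^{-1}.
 \label{eq:gram}
\end{equation}
The matrix
\[
 \Gamma_{jj'}=\sqrt{T_jT_{j'}}\sum_x(G_{T_j}*G_{T_{j'}})(x)^2
\]
has entries comparable to $D^{-|j-j'|/2}$, with absolute constants. We fix $D$ so that $\Gamma$ is uniformly diagonally dominant.

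Let $r=e^L\sqrt{T_0}$. Summing \eqref{eq:gram} over $|x|\le e^Lr$, and using that $K'$ is at most a power of $L$, we get
\begin{equation}
 \sum_x|\EE\,g(0)g(x)|\le C,\qquad \sum_x\EE\,g(0)g(x)\ge c.
 \label{eq:signal}
\end{equation}
The case $x=0$ gives $\|g\|_2^2\le C/T_0$.

The error in \eqref{eq:gram} cannot be summed over all the distances needed at scale $L'$, so we use screening. Truncating $G_T$ to $B_{r/2}$ changes $g$ by at most $\exp(-ce^L)$, and gives it radius $r$. Apply Lemma \ref{lem:screen} to the truncated function, with $p=3\Lambda$ and $N=L'^2$. This removes $O(\log L)$ dimensions. By \eqref{eq:fastcov}, the sites with $e^Lr<|x|\le e^{\Lambda L'}$ add at most $Cr^2T_0^{-1}e^{-(p-2)L}+o(1)=o(1)$ to the sums. Thus \eqref{eq:signal} holds for every summation radius between $e^Lr$ and $e^{\Lambda L'}$. Together with \eqref{eq:fast}, this gives \eqref{eq:norm} at scale $L'$.

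\medskip\noindent\textbf{The noise.}
We first show that
\begin{equation}
 \|\EE^\xi(X^a)^2\|_2+\|\EE^\xi(Y^b)^2\|_2\le L^{1+o(1)}/T.
 \label{eq:quenched}
\end{equation}
Write $Y^b=Y'+Y''$, where $Y''$ is the average of $g^{b,+}(S_t)$ over the window. With $q=\EE^\xi(Z^b)^2$, the orthogonality behind \eqref{eq:noise} gives
\[
 \EE^\xi Y'^2\le\frac{2\ell}T\sum_xG_T(x)q(x).
\]
By Lemma \ref{lem:avg} and (b), this has norm at most $L^{1+o(1)}/T$. The mean of $\EE^\xi Y''^2$ is at most $2\EE(Y^b)^2+2\EE Y'^2\le L^{1+o(1)}/T$. Its variance is at most $CT^{-2}\log T$, by Lemma \ref{lem:wick} with $\kappa$ the law of $(S_s,S_t)$. Reversing time gives the bound for $X^a$, and \eqref{eq:quenched} follows.

Next decompose $W^{abj}=M^-+M^++g^{abj}$, where
\[
 M^-=\sqrt T\,(X^a-\EE^\xi X^a)\,Y^b,\qquad
 M^+=\sqrt T\,(\EE^\xi X^a)(Y^b-\EE^\xi Y^b).
\]
The first term has mean zero given $\xi$ and the future of the walk. The second has mean zero given $\xi$ and the past. Each is therefore uncorrelated with its shifts by more than $3T$. Conditional independence, the Cauchy--Schwarz inequality and \eqref{eq:quenched} give $\EE(M^\pm)^2\le L^{2+o(1)}/T$. Hence $V_{n_0}(M^\pm)\le L^{2+o(1)}$.

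View $V_{n_0}(M^-)+V_{n_0}(M^+)$ as a quadratic form in the coefficient vector. Its trace is at most $K'L^{2+o(1)}$. On a subspace of dimension at least $K'/2$, it is thus at most $L^{2+o(1)}$ times the squared norm. The averages of $M^\pm$ over $n_0$ shifts are uncorrelated at lags above $2n_0$, so their noise obeys the same bound for every $n$. The term $g(S)$ has noise at most $CL'$ for $n\le e^{\Lambda L'}$, by \eqref{eq:noise} and \eqref{eq:signal}. These estimates prove both bounds in (b) at scale $L'$.

Section \ref{sect:norm} gives an array of size $K'/2-O(\log L)$, which exceeds $\lceil L'^{\alpha+1/2}(\log L')^{1.1}\rceil$. This proves Proposition \ref{prop:array}. $\Box$

\section{Localization of the walker}
\label{sect:loc}

\subsection{A statistically stable image}

Let $L$ be a large power of two, take an array of size $K=L^{250}$, and put $\la=L^{16}$. Choose $T=T_0$ divisible by $2\ell\lceil e^{2L}\rceil$. The \emph{image} of a piece of record with $3T$ steps is
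\[
 Y=T^{-1/2}\sum_{T\le t<2T}Z_t\in\mathbb R^K.
\]

\begin{lemma}
\label{lem:tail}
There is an event $\cG$, determined by the first $3T$ steps and the scenery in $B_{4T}$, such that $\PP(\cG^c)\le e^{-L}$ and
\[
 \PP\big(\cG,\ |v\cdot Y|>\la^7\big)\le e^{-\la}\qquad\text{for every unit vector } v.
\]
\end{lemma}

\noindent The proof is in appendix \ref{ap:tail}. The threshold $\la^7=L^{112}$ is much smaller than $\sqrt K$, so an image seldom points in a prescribed direction.

Let $Y_k$, for $0\le k<L^4$, be the images of the record on the blocks $[3kT,3(k+1)T]$. Let $\cG^*$ be the event that the shift of $\cG$ holds for each block. Put $n=\lceil\exp L^{14}\rceil$. The \emph{test} $H$ is the set of color sequences whose first $n$ steps contain a piece with image $Y'$ such that
\[
 Y_k\cdot Y'>\la^7|Y'|\quad\text{for some } k.
\]
It is determined by $\chi_0,\dots,\chi_n$. In $\PP^\xi_x(H)$, both $\xi$ and $H$ are fixed and a new walk is tested.

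\begin{proposition}
\label{prop:test}
We have $\EE\,\PP_0^\xi(H^c)\le C/L$, and $\EE[1_{\cG^*}\PP^\xi_x(H)]\le e^{-\la/3}$ for $|x|>2n$.
\end{proposition}

\noindent\emph{Proof.} The $Y_k$ and $\cG^*$ use only the scenery in $B_{4L^4T}$. The tested walk from $|x|>2n$ stays outside $B_n$. If these two parts of the scenery were independent, Lemma \ref{lem:tail} with $v=Y'/|Y'|$ would give the bound $nL^4e^{-\la}$. By \eqref{eq:H}, their joint law has a density of squared norm at most $3/2$ with respect to the product law. The Cauchy--Schwarz inequality gives the second claim.

For the first claim, let $\cJ=\EE^\xi Y=\sqrt T\sum_xG_T(x)g^+(x)$. Property (a) and the smoothness of $G_T$ give $\EE|\cJ|^2\ge2cK$. Lemma \ref{lem:wick} bounds the variance of $|\cJ|^2$ by $CK$, and (b) gives $\EE|Y|^2\le KL^2$. Call $x$ \emph{clear} if
\[
 |\cJ(x)|^2\ge cK,\qquad \EE^\xi_x|Y|^2\le KL^3.
\]
A site is clear with probability at least $1-C/L$. By stationarity and Markov's inequality, at least half of the blocks start at clear sites, except with probability $C/L$.

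We use the inequality $\PP(V\ge\EE V/2)\ge(\EE V)^2/(4\EE V^2)$, valid when $\EE V>0$. With Markov's inequality, it shows that a block started at a clear site $x$ satisfies
\begin{equation}
 Y_k\cdot\cJ(x)\ge cK,\qquad |Y_k|^2\le KL^8
 \label{eq:marked}
\end{equation}
with conditional probability at least $cL^{-3}$. There are $L^4$ blocks, so some block starts at a clear site and satisfies \eqref{eq:marked}, except with probability $C/L$.

Fix this block. The image $Y'$ of a new walk from $x$ satisfies $\EE^\xi_x(Y_k\cdot Y')\ge cK$ and $\EE^\xi_x(Y_k\cdot Y')^2\le K^2L^{11}$. So with probability at least $cL^{-11}$ we have both $Y_k\cdot Y'\ge cK$ and $|Y'|^2\le KL^{16}$. The test is then passed, since $c\sqrt KL^{-8}>\la^7$.

It remains to provide $L^{12}$ such trials. We have $\log(|x|+3T)=O(L)$. A walk from $0$ or from $x$ therefore avoids $x$ during $[3T,n/(2L^{12})]$ with probability at most $CL/\log n=CL^{-13}$. So, except with probability $C/L$, the tested walk completes $L^{12}$ successive blocks started at $x$ before time $n$. These are independent trials by the strong Markov property, and they all fail with probability at most $e^{-cL}$. $\Box$

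\subsection{The blurred data}

Let $H_i,n_i$ correspond to $L_i=2^i$. For a large integer $i_0$, define
\[
 \pi(x)=\PP^\xi_x\Big(\bigcap_{i\ge i_0}H_i\Big).
\]
Let $A$ be the adjacency operator on real $l_2(\ZZ^2)$, and $D_a$ the projection on the sites of color $a$. For a word $w=(w_0,\dots,w_k)$, put $\Pi_w=4^{-k}D_{w_0}AD_{w_1}\cdots AD_{w_k}$.

\begin{proposition}
\label{prop:data}
Almost surely $\pi$ is summable, and $\PP(\pi=0)\le C2^{-i_0}$. For each word $w$ there is a sequence of functions of $(\chi_t)_{t\ge0}$ that converges in probability, on $\{\pi\ne0\}$, to
\begin{equation}
 \langle\pi,\Pi_w\pi\rangle/\langle\pi,\pi\rangle.
 \label{eq:data}
\end{equation}
\end{proposition}

\noindent Thus the record yields all the color correlations near the origin, blurred at both ends by the unknown weight $\pi$.

\medskip\noindent\emph{Proof.} The bound on $\PP(\pi=0)$ follows from $\pi(0)\ge1-\sum_{i\ge i_0}\PP^\xi_0(H_i^c)$. Put $\tau_i=\lceil\exp L_i^{15}\rceil$. Almost surely $\cG^*$ holds at all large levels, so Proposition \ref{prop:test} gives
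\begin{equation}
 \sum_{i\ge i_0}\ \sum_{\tau_i<|x|\le\tau_{i+1}}\PP^\xi_x(H_i)<\infty
 \qquad\text{almost surely.}
 \label{eq:dom}
\end{equation}
In particular $\pi$ is summable.

Let $\mathfrak m$ be the sum over $x$ of the laws of two-sided walks through $x$ at time $0$. It is shift invariant. Let $E_i$ be the set of paths $\omega$ such that $|\omega_0|\le\tau_i$, the colors on $[0,k]$ spell $w$, and the colors read backward from time $0$ and forward from time $k$ both pass $H_{i_0},\dots,H_i$. The indicators of $E_i$ converge pointwise to that of a set $E_\infty$, and $\mathfrak m(E_\infty)=\langle\pi,\Pi_w\pi\rangle$. They have an integrable majorant by \eqref{eq:dom}. Hence $\mathfrak m(E_i\triangle E_\infty)\to0$ almost surely.

For $j\le i$, let $N_{ij}(w)$ count the times $t\in[3n_i,\tau_i]$ with $(S_{t+s})_s\in E_j$. The count $N_{ii}(w)$ is a function of the record, because $|S_t|\le\tau_i$ is automatic. Condition on $\xi$ and the walk up to time $n_i$. This fixes $E_j$ and $E_i$, and the event at time $t$ involves only times from $t-n_i$ on. Since $p_{t-2n_i}\le C/t$, the conditional mean of $|N_{ii}-N_{ij}|$ is at most
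\begin{equation}
 C\,\mathfrak m(E_i\triangle E_j)\log\tau_i.
 \label{eq:count}
\end{equation}

Let $\mathcal N(t)$ be the number of visits to $0$ up to time $t$. The ratio $\mathcal N(t)/\log t$ converges in law to an exponential variable \cite{ET}. Also $\log n_i=o(\log\tau_i)$, so $\mathcal N(3n_i)/\mathcal N(\tau_i)\to0$ in probability. Each $E_j$ belongs to the countable family of finite unions of path segments. The ratio ergodic theorem for recurrent Markov chains, applied to this whole family, gives $N_{ij}/\mathcal N(\tau_i)\to\mathfrak m(E_j)$ in probability as $i\to\infty$.

Letting $j\to\infty$ and using \eqref{eq:count}, we get $N_{ii}(w)/\mathcal N(\tau_i)\to\langle\pi,\Pi_w\pi\rangle$ in probability. The required function is $N_{ii}(w)$ divided by the sum of the counts for the one-letter words. $\Box$

\section{Resolution analysis}
\label{sect:res}

We now show that the data \eqref{eq:data} determine the color of every site. The only property of $\mu$ needed for this is finite energy.

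\subsection{Definitions}

\begin{definition}
An intertwiner from $\xi$ to $\eta$ is a bounded operator $U$ on $l_2(\ZZ^2)$ with $UA=AU$ and $UD_a^\xi=D_a^\eta U$ for each color $a$.
\end{definition}

\noindent We put $u(x,y)=(U\delta_x)(y)$. It vanishes unless $\xi(x)=\eta(y)$. For a set $B$, let $\cY(B)$ be the union of the supports of $U\delta_x$, for $x\in B$.

The \emph{degree} of a polynomial in $A$ and the $D_a$ counts only the factors $A$. A polynomial of degree $j$ enlarges supports by distance at most $j$. A family of vectors \emph{generates} another vector \emph{in $j$ steps} if that vector is a sum of polynomials of degree at most $j$ applied to the family.

\begin{definition}
The four sides of a sphere centered at $o$ are its intersections with the open quadrants at $o$. A ball $B_s(o)$ with $s\ge2$ is fertile if no side of a larger concentric sphere is monochromatic.
\end{definition}

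\noindent The point masses in a fertile ball $B_s(o)$ generate those in $B_{s+j}(o)$ in $j$ steps. Indeed, applying $A$ on a side and subtracting the inner neighbors gives $\delta_x+\delta_{x'}$ for all consecutive sites of the next side. A color projection splits one such pair, and subtraction splits the others. The axis sites follow by one more subtraction. Therefore
\begin{equation}
 \cY(B_{s+j}(o))\subset\cY(B_s(o))+B_j.
 \label{eq:spread}
\end{equation}

\begin{definition}
Let $y\in\cY\subset\ZZ^2$ and let $e$ be a unit lattice vector. The pair $(y,e)$ is a tip of $\cY$ of depth $j$ if $y$ is the only site of $\cY$ within distance $j$ of $y+je$.
\end{definition}

\noindent A finite nonempty set has a tip of every depth in each direction $e$. To find one, maximize $(e+e^\perp)\cdot y$, and then $e\cdot y$. The same works with $-e^\perp$. If there is only one such tip $y$ in direction $e$, the two choices agree, and
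\begin{equation}
 \cY\subset\{y':(e\pm e^\perp)\cdot(y'-y)\le0\text{ for both signs}\}.
 \label{eq:cone}
\end{equation}

\subsection{Results}

\begin{theorem}
\label{thm:rigid}
There is a set of sceneries of full $\mu$ measure such that, for any $\xi$ and $\eta$ in it, the existence of a nonzero intertwiner implies $\xi\cong\eta$.
\end{theorem}

\noindent The statement covers all pairs in the set, so it applies to arbitrarily dependent $\xi$ and $\eta$. This is what the proof of the main theorem needs.

\medskip\noindent\emph{Proof of Theorem \ref{thm:main}.}
Given $\chi$, draw $(\xi,S)$ and $(\eta,S')$ independently from the conditional law. Each pair has the original distribution. Let $\pi,\pi'$ be their weights. Both are nonzero except with probability $C2^{-i_0}$. By Proposition \ref{prop:data}, they then almost surely give the same numbers \eqref{eq:data}. Normalize them in $l_2$.

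The $\Pi_w$ span the algebra generated by $A$ and the $D_a$, which is closed under adjoints. So for polynomials $P$, the map $P^\xi\pi\mapsto P^\eta\pi'$ is well defined and isometric. The closure of its domain and the orthogonal complement are invariant under the algebra. Extending the map by zero on the complement gives a nonzero intertwiner. Theorem \ref{thm:rigid} and $i_0\to\infty$ show that $\xi\cong\eta$ almost surely.

Consequently, the conditional law of the scenery given $\chi$ is almost surely carried by one equivalence class. This class is countable. Let $\mathcal A(\chi)$ be an atom of largest mass, with ties broken lexicographically. $\Box$

\subsection{Proofs}

For a large integer $R$, put
\[
 j_0=\lceil\log^2R\rceil,\qquad m=j_0^2,\qquad \rho=j_0^3.
\]
Fix a quadrant, say the positive one. The descendants of $x$ in generation $k$ are the sites $x+(a,k-a)$, for $0\le a\le k$. We say that $x$ \emph{branches} into that quadrant if none of its generations $1,\dots,j_0$ is monochromatic. Almost surely, the following hold in $B_{2R}$ for all large $R$.
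\begin{enumerate}
\item[(E1)] No diagonal segment of $j_0$ sites is monochromatic.
\item[(E2)] Distinct directed horizontal or vertical segments of $j_0$ sites carry distinct words.
\item[(E3)] For each diagonal segment of $m$ sites and each of the two quadrants transverse to it, the segment contains a black site and a white site that branch into that quadrant.
\end{enumerate}
Each instance fails with probability at most $Ce^{-cj_0}$, by finite energy. For (E2), use $j_0/4$ disjoint pairs of corresponding sites. For (E3), use $j_0/2$ sites with disjoint triangles of descendants. Each has the desired color and branches with conditional probability at least $\delta\prod_{k\ge1}(1-(1-\delta)^k)$. There are polynomially many instances, so the Borel--Cantelli lemma applies.

By (E1), every site $o$ is the center of a fertile ball of radius $s(o)=O(\log^2(2+|o|))$. The next lemma restricts the shape of the image of such a ball.

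\begin{lemma}
\label{lem:tips}
Suppose that $\xi,\eta$ satisfy (E1)--(E3) and $R$ is large. Let $B=B_s(o)$ be fertile in $\xi$, with $o\in B_R$ and $s\le m$. For each tip $(y,e)$ of $\cY(B)$ of depth $10m$ with $y\in B_R$, there is a direction $e'$ such that
\begin{equation}
 \eta(y+ie)=\xi(o+(s+i)e'),\qquad 0\le i\le9m.
 \label{eq:ray}
\end{equation}
Distinct tips have distinct $e'$, so there are at most four of them.
\end{lemma}

\noindent To use it we need a support that splits into well separated clusters, since each cluster has its own four tips.

\begin{lemma}
\label{lem:sparse}
For $\xi,\eta$ in a set of full measure, and all large $R$, there is a fertile ball $B=B_{2j_0}(o)$ of $\xi$, with $o\in B_{R/100}$, that has the following property. For every intertwiner, each site of $\cY(B)\cap B_{R/2}$ belongs to a subset of $\cY(B)$ of diameter at most $3\rho^2$, at distance more than $20m$ from the rest of $\cY(B)$. These subsets can be taken equal or disjoint.
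\end{lemma}

\noindent The lemmas are proved below. We first derive Theorem \ref{thm:rigid} from them.

Each cluster in Lemma \ref{lem:sparse} has at least four tips, so by Lemma \ref{lem:tips} there is at most one cluster. Fix $x$. For large $R$ it lies within $R/50$ of $o$. By \eqref{eq:spread}, the support of $U\delta_x$ in $B_{R/4}$ has diameter at most $R/20$. If the support were infinite, we could fix $y_0$ in it, choose a distant $y$ in it, and take $R=4|y|$. This would give $|y-y_0|\le|y|/5$, which is false. So every $U\delta_x$ has finite support.

Now fix a horizontal row and identify it with $\ZZ$. For $o$ in the row let $\cY_o=\cY(B_{s(o)}(o))$. It is finite, and it is nonempty by \eqref{eq:spread} and $U\ne0$. Letting $R\to\infty$ in Lemma \ref{lem:tips}, we see that it has exactly four tips of infinite depth. They correspond one to one to the four directions $e'$, and \eqref{eq:ray} holds for all $i\ge0$.

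The tip with $e'=e_1$ defines a parametrized lattice line $\gamma_o^+$, such that $\eta(\gamma_o^+(k))=\xi(k)$ for $k\ge o+s(o)$. By (E2) this parametrized line does not depend on $o$. Letting $o\to-\infty$, we see that it carries the colors of the whole row. The same is true of the line obtained from $e'=-e_1$. By (E2) the two lines are one parametrized line $\gamma$.

The two tips are thus at $\gamma(o\pm s(o))$, and \eqref{eq:cone} gives $\cY_o\subset B_{s(o)}(\gamma(o))$. For $x$ in the row and distant $o$, \eqref{eq:spread} shows that $U\delta_x$ is supported in $B_{|x-o|}(\gamma(o))$. Take one $o$ on each side of $x$. The two balls meet only at $\gamma(x)$. Doing this for every row, we obtain
\[
 U\delta_x=c_x\delta_{\gamma(x)}\qquad\text{for all }x\in\ZZ^2.
\]

Some $c_x$ is nonzero. The identity $UA=AU$ then shows that $c_x$ is constant, and that $\gamma$ maps the neighbors of each site bijectively onto the neighbors of its image. A closed path of four steps with no backtracking is a unit square. So $\gamma$ maps unit squares to unit squares, and it is a lattice isometry. Finally $\xi=\eta\circ\gamma$, because $U$ preserves colors. $\Box$

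\subsubsection{Proof of Lemma \ref{lem:tips}}

Take $o$ as the origin in $\xi$. For $|x|=s+i\le10m$ with $i\ge0$, put $\varphi(x)=u(x,y+ie)$. On each sphere, the support of $\varphi$ has the single color $\eta(y+ie)$.

Evaluate $UA\delta_x=AU\delta_x$ at $y+(i+1)e$. This site is at distance $i+1$ from $\cY(B)$, and its only neighbor within distance $i$ of $\cY(B)$ is $y+ie$. By \eqref{eq:spread},
\begin{equation}
 \varphi(x)=\sum_{x'\sim x,\ |x'|=|x|+1}\varphi(x'),\qquad s\le|x|<10m.
 \label{eq:rec}
\end{equation}
The same calculation at $y+e$ gives $u(x,y)=0$ for $|x|<s$. Since $y\in\cY(B)$, the function $\varphi$ is nonzero on the sphere of radius $s$, and hence on all the spheres.

Suppose that $\varphi$ vanishes on $k$ consecutive sites of a side. By \eqref{eq:rec}, its values on their $k+1$ outer neighbors have equal modulus. If these neighbors are not monochromatic, the values are all zero. With (E1), it follows that $\varphi$ vanishes on all descendants of a zero that branches outward.

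On each side of the sphere of radius $3m$, (E3) supplies such a zero among the first $m$ sites and among the last $m$ sites. Indeed, $\varphi$ cannot be nonzero at both a black and a white site. Therefore, on the spheres of radii between $6m$ and $10m$, $\varphi$ is supported within distance $m$ of the axes.

Suppose that $\varphi$ is nonzero off the axes at radius $10m$. By symmetry, let this happen above the positive horizontal axis, and let $b\ge1$ be the highest such row of that strip. By \eqref{eq:rec}, $\varphi$ is a nonzero constant along row $b$, for radii between $6m$ and $10m$. If $\varphi$ is also nonzero below the axis at radius $10m$, it is a nonzero constant along the lowest such row. If not, \eqref{eq:rec} shows that along row $b-1$ it is an affine function of the radius, with nonzero slope. In either case, there is a second row on which $\varphi$ vanishes at most once. Two distinct segments of $j_0$ sites then carry the same word, contrary to (E2).

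So at radius $10m$ the support lies on the axes. By \eqref{eq:rec} this is true at all radii, and $\varphi$ is constant along each half-axis. One of the constants is nonzero, which gives \eqref{eq:ray}. The last claim is (E2) for $\eta$. $\Box$

\subsubsection{Proof of Lemma \ref{lem:sparse}}

\textbf{Seeds.} Let $q$ be a large fixed multiple of four. A \emph{seed} is a translate of the following pattern on $\{0,\dots,q+1\}\times\{-2,\dots,3\}$. The site $(k,i)$ is black if $1\le k\le q$ and $i\in\{0,2,3\}$, and white otherwise. Its entry is $v=(1,0)$ and its center is $o=(q/2,0)$.

Write $D_\bullet$ and $D_\circ$ for the black and white projections. Starting from $\delta_v$, the operator $D_\bullet A$ generates all $\delta_{(k,0)}$ with $1\le k\le q$. For $2\le k\le q-1$,
\[
 D_\bullet AD_\circ A\,\delta_{(k,0)}=2\delta_{(k,0)}+\delta_{(k,2)},\qquad
 D_\circ A\,\delta_{(k,2)}=\delta_{(k,1)}.
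\]
The point masses at a site and at three of its neighbors generate the one at the fourth neighbor. Thus $\delta_v$ generates the point masses in $B_{q/4}(o)$ in $C$ steps.

Call the seed \emph{good up to} $j$ if the spheres about $o$ with radii in $(q/4,j]$ have no monochromatic side. Then $\delta_v$ generates the point masses in $B_j(o)$ in $j+C$ steps. Suppose that we condition on the pattern and on other sites, leaving at least $i/2-5$ free sites on each side of radius $i\le j$. By finite energy, the seed is good up to $j$ with probability at least $1/2$, if $q$ is large enough.

\medskip\noindent\textbf{An isolated source in $\xi$.}
Let $n=\lfloor(\log R)^{1/3}\rfloor$ and $z=v-(n+1)e_1$. Ask for a seed that is good up to $2j_0$, such that $z$ is black and $B_{n+1}(z)\setminus\{z,v\}$ is white. The extra prescription is compatible with the seed and covers at most half of each side. The event depends on a ball of radius $2j_0$, and has conditional probability at least $\delta^{Cn^2}=R^{-o(1)}$. There are more than $R$ disjoint balls of that radius in $B_{R/100}$. So almost surely the event occurs there for all large $R$.

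The ball $B=B_{2j_0}(o)$ is fertile by (E1). Since $D_\bullet A^{n+1}\delta_z$ is $\delta_v$ plus a multiple of $\delta_z$, the vector $\delta_z$ generates the point masses in $B$ in $3j_0$ steps. Hence $\cY(B)$ lies within $3j_0$ of the support of $g=U\delta_z$. As $z$ is the only black site of $B_n(z)$, the intertwining gives
\begin{equation}
 D_\bullet g=g,\qquad D_\bullet Ag=0,\qquad D_\bullet Pg\in\mathbb Rg\quad\text{if }\deg P\le n.
 \label{eq:rel}
\end{equation}

\noindent\textbf{Its support in $\eta$.}
Call $y$ \emph{bad} if no seed of $\eta$ centered in $B_{n/4}(y)$ is good up to $n/4$. If $y$ is not bad, then $\delta_y=P\delta_v$ for the entry $v$ of such a seed, with $\deg P\le n$. The adjacency matrix of a path with $q$ vertices is invertible, because $q$ is even. The first two relations in \eqref{eq:rel} therefore give $g(v)=0$. The third gives $g(y)=(D_\bullet P^*g)(v)=0$. So $g$ is supported on bad sites.

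Badness depends only on the colors in $B_n(y)$. Given the other colors, its probability is at most $e^{-c\sqrt n}$. To see this, try $\lfloor\sqrt n\rfloor$ disjoint balls in $B_{n/4}(y)$ for a seed that is good up to $\sqrt n$, and exclude monochromatic diagonal segments of $\lfloor\sqrt n/2\rfloor$ sites in $B_n(y)$.

Connect bad sites at distance at most $\rho$. Suppose that a chain starts in $B_R$ and reaches distance $\rho^2$ from its start. Select its first site, and then repeatedly select the site that follows the last visit within $2n$ of the previous selection. This gives $k=\lfloor\rho/2\rfloor$ bad sites, pairwise more than $2n$ apart, with consecutive distances at most $2\rho$. The probability of such a sequence is at most $CR^2(C\rho^2e^{-c\sqrt n})^k$, which is summable in $R$.

Thus, for large $R$, the components that meet $B_R$ have diameter at most $2\rho^2$. Assign each site of $\cY(B)$ to the component within $3j_0$ of it. Since $\rho-6j_0>20m$, this gives the required clusters. $\Box$

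\section{Summary}
\label{sect:sum}

One record of the colors seen by a planar simple random walk determines a finite range Gibbs scenery, provided that the field decorrelates across annuli of a fixed aspect ratio. In particular, the Ising model can be reconstructed on both sides of its phase transition and at the transition itself. Iterated cross-correlations supply enough stable statistics to recognize returns to the origin, and the constraints that remove the long range correlations use up only a few of them. The returns give blurred correlations of all orders, from which finite energy lets us recover each site.

The theorem does not cover Gibbs measures that violate \eqref{eq:H}, interactions with hard constraints, or other walks. It also gives no useful bound on the length of record needed to recover a finite piece of the scenery.

\appendix
\section{Screening and the moment formulas}
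\label{ap:mom}

\emph{Proof of Lemma \ref{lem:screen}.}
Put $s_n=(2M)^nr$. By the Markov property, $K_ng=\EE[g|\cF_{Ms_n}]$ maps centered functions of radius $s_n$ to centered functions of radius $s_{n+1}$. Its squared Hilbert--Schmidt norm is $I(s_n,Ms_n)\le1/2$. The tower property gives
\[
 \|\EE[g|\cF_R]\|_2\le\|K_{n-1}\cdots K_0g\|_2,\qquad R\ge s_n,
\]
which proves \eqref{eq:mix}.

By the inequality of the arithmetic and geometric means, the product of the $k$ largest singular values of $K_i$ is at most $k^{-k/2}$. This product is the norm of the $k$th exterior power, so it is submultiplicative. Hence the $k$th singular value of $K_{n-1}\cdots K_0$ is at most $k^{-n/2}$.

Take $k=\lceil(2M)^{4p}\rceil$. For each power of two $n\le N$, require $g$ to be orthogonal to the first $k$ right singular vectors of this product. With $\EE g=0$, these are at most $C_p\log N$ constraints. If $s_n\le R<s_{n+1}$ and $1\le n\le N$, use the largest power of two not exceeding $n$. It gives $\|\EE[g|\cF_R]\|_2\le k^{-n/4}\|g\|_2$, which is \eqref{eq:fast}. For $R<s_1$ the bound is trivial. $\Box$

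\medskip\noindent\emph{Proof of Lemma \ref{lem:avg}.}
A fraction $\eps$ of the pairs of times have $|t-s|\le\sqrt{T_0}$. For the other pairs, $\EE[\Phi_s|S]$ and $\EE[\Phi_t|S]$ are independent, since by translation invariance they depend on disjoint sets of steps. Also $|S_t-S_s|\ge T_0^{1/8}$, except with probability $\eps$. On that event, \eqref{eq:mix} bounds the covariance given $S$ by $\eps$. Averaging over the pairs proves the lemma. $\Box$

\medskip\noindent\emph{Proof of Lemma \ref{lem:wick}.}
Put $r=e^L$. The covariance of $f_1(x_1)f_2(x_2)$ and $f_3(x_3)f_4(x_4)$ is the sum of the pairings $(13)(24)$ and $(14)(23)$, and the fourth cumulant.

If one point is more than $2r$ from the other three, screening makes the cumulant zero. Otherwise the points can be split into two pairs, each of diameter at most $4r$. Let $d$ be the distance between the pairs. By \eqref{eq:mix}, the cumulant is at most $e^{CL}(1+d)^{-\nu}$. For each of the three splittings, smoothness bounds the $\kappa\otimes\kappa'$ mass of these configurations by $e^{CL}T_0^{-2}$. It bounds the mass of those with $d\le T_0^{1/4}$ by $e^{CL}T_0^{-5/2}$. So the cumulants contribute $\eps T_0^{-2}$.

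The first pairing contributes
\[
 \sum_{|u|,|v|\le2r}\EE[f_1(0)f_3(u)]\,\EE[f_2(0)f_4(v)]\sum_{x,y}\kappa(x,y)\kappa'(x+u,y+v).
\]
Removing the shifts from $\kappa'$ changes the inner sum by at most $4re^LT_0^{-9/4}$. This gives the term with $Q_{13}Q_{24}$, up to $\eps T_0^{-2}$. The other pairing is treated in the same way. $\Box$

\section{Proof of Lemma \ref{lem:tail}}
\label{ap:tail}

Write $Y=Y^{(1)}+Y^{(2)}+Y^{(3)}$, according to
\[
 Z_t=[Z_t-g^+(S_t)]+f^+(S_t)+(g^+-f^+)(S_t).
\]
Let $q=\EE^\xi ZZ^\top$. Divide $[T,2T)$ into blocks of length $b=\lceil e^{2L}\rceil$. Let $F_i$ be the sum of $f^+(S_t)$ over block $i$, and $J_i$ the set of sites within $e^L$ of the path in that block. Put $\Sigma_i=\EE[F_iF_i^\top\mid S,\xi|_{J_i^c}]$. By the Markov property, $\Sigma_i$ is a local function of the scenery and the steps.

Define $\cG$ by the conditions
\[
 |Y^{(3)}|\le1,\qquad \sum_i\Sigma_i\preceq2TL^2\,\mathrm{Id},\qquad
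 \sum_{t\in I}q(S_t)\preceq2TL^2\ell^{-2}\,\mathrm{Id},
\]
the last one for each residue class $I$ modulo $\ell$ in $[T,2T)$. By Definition \ref{def:array} and \eqref{eq:noise}, the means of the two matrix sums are at most half of these bounds. Lemma \ref{lem:avg} and Chebyshev's inequality apply to each entry, and (a) controls $Y^{(3)}$. This gives $\PP(\cG^c)\le e^{-L}$.

We use the following form of Bernstein's inequality \cite{Fre}. For a martingale started at zero with increments bounded by $h$, the probability that its modulus exceeds $x$ while its predictable variance is at most $w$ is at most $2\exp[-x^2/(2w+2hx)]$.

Along each residue class, the terms of $v\cdot Y^{(1)}$ are martingale differences. Apply the inequality with $x=\la L\sqrt T/\ell$ to the unnormalized sums, and add over the classes. On $\cG$ we get $|v\cdot Y^{(1)}|\le\la L$, except with probability $2\ell e^{-c\la^2}$.

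For $Y^{(2)}$, join blocks $i$ and $j$ when $J_i$ and $J_j$ are within distance $r_0$. All blocks stay within $\la\sqrt b$ of their starting points, except with probability $CTe^{-c\la^2}$. Joined blocks then start within $5\la\sqrt b$ of each other. From any initial position, the expected number of blocks that start in a given ball of this radius is at most $C\la^2L$. Applying Markov's inequality and the strong Markov property $\la^2$ times, we see that this number exceeds $C\la^4L$ with probability at most $e^{-c\la^2}$. The same holds backward in time. So all degrees in the graph are below $\la^5$, except with probability $CTe^{-c\la^2}$.

Given such a path, partition the blocks into at most $\la^5$ classes without edges. For one class, condition also on the scenery outside the union of its sets $J_i$. Its $F_i$ are then independent by the Markov property. They are centered by screening, and have covariances $\Sigma_i$. On $\cG$, their sum in direction $v$ is at most $\la L\sqrt T$ in modulus, except with probability $2e^{-c\la^2}$. Thus $|v\cdot Y^{(2)}|\le\la^6L$. Since $1+\la L+\la^6L\le\la^7$ and the exceptional probabilities add to less than $e^{-\la}$, the lemma follows. $\Box$

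\section{Proof of Corollary \ref{cor:main}}
\label{ap:ex}

\subsection{Exponential mixing}

By the Markov property, $I(r,Mr)$ does not change if we replace $B_r$ by its outer layer of width $r_0$. Each coloring of this layer has probability at least $\delta^{Cr}$. Hence $I(r,Mr)\le C\delta^{-Cr}e^{-cMr}$, which gives \eqref{eq:H} for large $M$.

\subsection{The critical models}

Let $Q_n=[-n,n]^2$. We use two facts about the critical random cluster model with $1\le q\le4$, from \cite{DST}, and from \cite{DHN} when $q=2$. First, under any boundary conditions, the annulus between $Q_n$ and $Q_{2n}$ has no open crossing from its inner to its outer boundary with probability at least $c$. Second, the probability of any event depending on the edges of $Q_n$ changes by at most a constant factor when the boundary conditions on $Q_{4n}$ change. The Potts measure at the critical point is unique \cite{DST}.

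Consider the free Potts model on $Q_{16r}$, coupled to the random cluster measure $\phi$ by coloring the clusters independently \cite{Gri}. Let $\sigma$ be the colors on $Q_r$, and $\tau$ those on the boundary of $Q_{16r}$. Let $E$ be the event that no open path joins $Q_r$ to the boundary of $Q_{2r}$, or $Q_{8r}$ to the boundary of $Q_{16r}$.

Given $(\sigma,\tau)$, the edges have the random cluster law with the prescribed sites wired, conditioned on the decreasing event that sites of different colors are not connected. The FKG inequality and the first fact give $\PP(E\mid\sigma,\tau)\ge c$. On $E$, the probability that the cluster colors agree with $(\sigma,\tau)$ factorizes. Thus
\[
 \PP(\sigma,\tau)\asymp\PP(\sigma,\tau,E)=\phi[F_\sigma F'_\tau]\asymp\phi[F_\sigma]\,\phi[F'_\tau].
\]
Here $F_\sigma\ge0$ depends on the edges of $Q_{2r}$, and $F'_\tau\ge0$ on the edges outside $Q_{8r}$. The last step is the second fact.

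It follows that the law of $\xi|_{B_r}$ given $\cF_{32r}$ has a density between $1/C_0$ and $C_0$ with respect to its unconditional law, uniformly in $r$. Consider the colorings of the balls $B_{64^kr}$ as a Markov chain running inward. The lower bound makes each step contract total variation by $1-1/C_0$. The upper bound, used in the last step, turns this into a uniform estimate on the density. So the density of $\xi|_{B_r}$ given $\cF_{64^kr}$ is within $2C_0(1-1/C_0)^{k-1}$ of one. This proves \eqref{eq:H}.

\subsection{The Ising model}

The case $\beta=\beta_c$ is $q=2$ above. For $\beta\ne\beta_c$, the magnetization with plus boundary conditions relaxes exponentially,
\[
 0\le\langle\sigma_0\rangle^+_{B_n}-\langle\sigma_0\rangle^+\le Ce^{-cn}.
\]
See \cite{ABF} for $\beta<\beta_c$, and \cite{BLP,DGR} for $\beta>\beta_c$. Every conditional law in $B_R$ is stochastically below the one with plus boundary conditions. Under a monotone coupling, averaged over boundary conditions drawn from the plus phase $\mu^+$, the expected number of disagreements in $B_{R/2}$ is at most $CR^2e^{-cR}$. So $\mu^+$ mixes exponentially, and by symmetry so does $\mu^-$.

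Every Gibbs measure is a mixture of $\mu^+$ and $\mu^-$ \cite{Aiz,Hig}. When they differ, their magnetizations have opposite signs. By \eqref{eq:mix} and the ergodic theorem, the time average of the record converges to the magnetization of the phase. We read the phase from its sign and apply the corresponding map $\mathcal A$. $\Box$

\end{document}
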